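\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Haus}{\mathscr{H}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title[The Gaussian isoperimetric problem in $H^n_{\R}$ and $S^n$]{The Gaussian isoperimetric problem in $H^n_{\R}$ and $S^n$, and radial log-concave densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
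We prove that half-spaces are the isoperimetric sets, for every volume, in the real hyperbolic space with density $e^{-\beta\cosh r}$. We also solve the isoperimetric problem on the sphere with the von Mises--Fisher density $e^{\beta\cos r}$. These are the analogues in constant curvature of the Gaussian isoperimetric theorem. The same argument shows that, for a large class of radial log-concave densities on $\R^n$ and $H^n_{\R}$, the hyperplanes through the origin are the only bisectors of least area. We obtain the exact Cheeger constant of $e^{-|x|^p}$ for $p\ge2$ in every dimension and, with a further argument, for each $p>1$ in high dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$, and let $M$ be $H^n_{\R}$, $\R^n$ or $S^n$, with curvature $K=-1$, $0$ or $1$. Fix $o\in M$, write $r$ for the distance from $o$, and put
\[
\rho=\cosh r-1,\qquad \rho=r^2/2,\qquad \rho=1-\cos r
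\]
in the three cases. We consider radial densities $f=e^{-\Phi(\rho)}$, always normalized to have total mass one. The weighted volume and perimeter of a set $E$ of locally finite perimeter are
\[
V_f(E)=\int_Ef\,d\Haus^n,\qquad P_f(E)=\int_{\partial^*E}f\,d\Haus^{n-1}.
\]
Sets that differ by a null set are identified. We call $E$ \emph{isoperimetric} if it attains
\begin{equation}\label{eq:problem}
\inf\bigl\{P_f(F):V_f(F)=v\bigr\}
\end{equation}
for $v=V_f(E)\in(0,1)$. A \emph{hyperplane} is a complete totally geodesic hypersurface, and a \emph{half-space} is one of its two sides.

We say that $f$ is \emph{Gaussian} if $\Phi(\rho)=\beta\rho+\text{const}$ with $\beta>0$. On $H^n_{\R}$ this is the hyperboloid distribution \cite{Jensen}, and on $S^n$ the von Mises--Fisher distribution. Our main result, proved in Section \ref{sec:proof}, is the following.

\begin{theorem}\label{thm:H}
Let $\beta>0$ and $f\propto e^{-\beta\cosh r}$ on $H^n_{\R}$. For every $v\in(0,1)$, the isoperimetric sets of volume $v$ are exactly the half-spaces of volume $v$.
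\end{theorem}

On the sphere, the volumes of half-spaces do not fill the interval $(0,1)$, and a second family appears.

\begin{theorem}\label{thm:S}
Let $\beta>0$ and $f\propto e^{\beta\cos r}$ on $S^n$, and put $v_0=V_f(\{r>\pi/2\})$. The isoperimetric sets of volume $v$ are exactly the following sets of that volume: the geodesic ball centered at $-o$ if $v<v_0$, the hemispheres if $v_0\le v\le1-v_0$, and the geodesic ball centered at $o$ if $v>1-v_0$.
\end{theorem}

The Euclidean counterpart is the theorem of V. N. Sudakov and B. S. Tsirelson \cite{ST} and C. Borell \cite{Borell}, whose equality cases are due to E. Carlen and C. Kerce \cite{CK}. Theorem \ref{thm:H} does not require a positive Bakry--\'Emery curvature. For small $\beta$, that curvature is negative near $o$.

For radial log-\emph{convex} densities, centered balls solve Problem \eqref{eq:problem}. This was conjectured by K. Brakke (see \cite{RCBM}). It was proved by G. R. Chambers \cite{Chambers} in $\R^n$, by I. McGillivray \cite{McG} in $H^2_{\R}$, and by L. Silini \cite{Silini} in $H^n_{\R}$. The radial log-\emph{concave} problem is much less understood. S. Bobkov \cite{Bob03} and N. Huet \cite{Huet} obtained estimates up to constants. A. Kolesnikov and R. Zhdanov \cite{KZ} reduced the problem to an ordinary differential equation, and described the minimizers for $e^{-|x|^p}$ in the plane by numerical integration. For these densities we know of exact results only when $p=2$, and in the limiting case of the uniform measure on a ball \cite{BS}.

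The volume $v=1/2$ has a special interest, because for a log-concave measure on $\R^n$ it determines the Cheeger constant. R. Kannan, L. Lov\'asz and M. Simonovits \cite{KLS} asked whether half-spaces compute this constant up to a universal factor. We show that they compute it exactly for the following radial densities.

\begin{definition}\label{def:super}
Let $K\le0$. The density $f=e^{-\Phi(\rho)}$ is \emph{super-Gaussian} if $f\in C^2(M)$ and $\Phi\in C^1([0,\infty))\cap C^\infty((0,\infty))$ is convex, with $\Phi'>0$ on $(0,\infty)$.
\end{definition}

\begin{theorem}\label{thm:half}
For every super-Gaussian density on $\R^n$ or $H^n_{\R}$, the isoperimetric sets of volume $1/2$ are exactly the half-spaces whose boundary contains $o$.
\end{theorem}

This covers $e^{-|x|^p}$ for $p\ge2$. Section \ref{sec:power} treats the exponents below $2$.

\begin{theorem}\label{thm:power}
For every $p>1$ there is $n(p)$, with $n(p)=2$ if $p\ge2$, such that the conclusion of Theorem \ref{thm:half} holds for $f\propto e^{-|x|^p}$ on $\R^n$ whenever $n\ge n(p)$.
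\end{theorem}

The statement is false for $p=1$, see Remark \ref{rmk:one}. Write $\omega_n$ for the volume of the Euclidean unit ball.

\begin{corollary}\label{cor}
For $p>1$, $n\ge n(p)$ and $f\propto e^{-|x|^p}$,
\[
\inf_{0<V_f(E)\le1/2}\frac{P_f(E)}{V_f(E)}=\frac{2\,\omega_{n-1}\,\Gamma\bigl(1+\frac{n-1}p\bigr)}{\omega_n\,\Gamma\bigl(1+\frac np\bigr)}.
\]
\end{corollary}

Theorems \ref{thm:half} and \ref{thm:power} concern only the volume $1/2$. We do not identify the other minimizers for those densities, nor the best value of $n(p)$ for $p<2$.

Our method is the one that Silini \cite{Silini}, following Chambers \cite{Chambers}, developed in $H^n_{\R}$. One symmetrizes about $o$ and compares the curvature of the generating curve with that of a tangent circle symmetric about the axis. One then shows that any curve other than the expected one must curl back, which the symmetrization forbids. The same scheme produced non-centered spheres for the Euclidean density $r^p$ in \cite{BBCLT}. What we add is the identity \eqref{eq:key} for the difference of the two curvatures, which does not involve the Lagrange multiplier and also controls unbounded curves. It is a weighted form of the Codazzi equation, and is related to the conserved quantity $\kappa e^{-|x|^2/2}$ of U. Abresch and J. Langer \cite{AL}. Section \ref{sec:power} borrows from F. Barthe and B. Maurey \cite{BM} the use of Bobkov's inequality to prove that central half-spaces are extremal.

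\section{Preliminaries}
We write $\sn r$ for $\sinh r$, $r$ or $\sin r$, and $\cs=\sn'$. Thus $\nabla\rho=\sn r\,\partial_r$ and $\nabla^2\rho=\cs r\cdot g$, where $g$ is the metric. The sphere of radius $R$ centered at $o$ is denoted by $S_R$. Except in Section \ref{sec:power}, the density is Gaussian or super-Gaussian.

\subsection{Existence, regularity and stability}
The following facts are standard, see \cite{Morgan,MP,RCBM}. Existence holds because the total mass is finite.

\begin{theorem}\label{thm:reg}
Let $f=e^{-\Phi(\rho)}$ be $C^1$ on $M$ and smooth away from $o$. For every $v\in(0,1)$ there is an isoperimetric set of volume $v$. Every isoperimetric set $E$ has the following properties.
\begin{itemize}
\item[--] $\partial E$ is an embedded $C^1$ hypersurface outside a closed singular set of dimension at most $n-8$. A point with a flat tangent cone is regular. The regular part is smooth away from $o$, and is $C^2$ if $f$ is $C^2$.
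\item[--] Let $\nu$ be the outer normal and $H$ the sum of the principal curvatures. On the regular part,
\begin{equation}\label{eq:cmc}
H_f:=H-\Phi'(\rho)\,\partial_\nu\rho
\end{equation}
is equal to a constant $\lambda$.
\item[--] Let $A$ be the second fundamental form. Every smooth $\varphi$ with compact support in the smooth part of $\partial E$ and with $\int\varphi f=0$ satisfies
\[
\int_{\partial E}\Bigl(|\nabla\varphi|^2-\bigl(|A|^2+(n-1)K-\nabla^2\ln f(\nu,\nu)\bigr)\varphi^2\Bigr)f\ge0.
\]
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:spheres}
If $S_R$ is a component of the boundary of an isoperimetric set, then $K=1$ and $R\ge\pi/2$.
\end{lemma}
\begin{proof}
Take for $\varphi$ a first spherical harmonic on $S_R$. Its eigenvalue is $(n-1)/\sn^2R=|A|^2+(n-1)K$. Stability therefore gives $\Phi''\sn^2R+\Phi'\cs R\le0$, and so $\cs R\le0$.
\end{proof}

On a hyperplane at distance $a$ from $o$, the function $\partial_\nu\rho$ is constant and equal to $\pm\sn a$. Hence $H_f$ is constant on every hyperplane through $o$, and on all hyperplanes if $f$ is Gaussian.

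\subsection{The model plane}
Fix an oriented geodesic through $o$, called the \emph{axis}, and a totally geodesic surface $M^2$ containing it. Let $M^2_+$ be one of the two closed half-planes bounded by the axis. On $M^2_+$ let $\alpha\in[0,\pi]$ be the polar angle, and set $y=\sn r\sin\alpha$. Then
\begin{equation}\label{eq:y}
\nabla^2y=-Ky\,g,\qquad|\nabla y|^2=1-Ky^2,\qquad\langle\nabla y,\nabla\rho\rangle=y\cs r.
\end{equation}
When $K\le0$ we also use Fermi coordinates. Here $\eta$ is the distance from the axis, $\xi$ is the signed distance from $o$ of the foot point, and $g=\cs^2\eta\,d\xi^2+d\eta^2$. The fields $X=\partial_\eta$ and $Y=\partial_\xi/\cs\eta$ form, up to sign, the frame of \cite{Silini}. We have
\begin{equation}\label{eq:fermi}
\nabla y=\cs\eta\,X,\qquad Y\rho=\sn\xi.
\end{equation}

\subsection{Symmetrization}
Let $E^*$ be the set obtained from $E$ by replacing each slice $E\cap S_r$ with the cap of the same area centered at $\alpha=0$. Then $V_f(E^*)=V_f(E)$ and $P_f(E^*)\le P_f(E)$, see \cite{MHH,MP}. So $E^*$ is isoperimetric whenever $E$ is. If $E^*$ is bounded by a centered sphere, then clearly $E=E^*$. We need one more case of equality.

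\begin{lemma}\label{lem:rigid}
Let $f$ be as in Theorem \ref{thm:reg}. If $E$ is isoperimetric and $E^*$ is a half-space, then $E$ is a half-space.
\end{lemma}
\begin{proof}
We may assume that $\Pi=\partial E^*$ is not a centered sphere. Let $h_0$ be the value of $\partial_\nu\rho$ on $\Pi$. Put $\varphi(r)=h_0/\sn r$ where $\sn r>|h_0|$, and $\varphi=\sgn h_0$ elsewhere. Let $\chi=\sqrt{1-\varphi^2}$, and write $\nu_r=\langle\nu,\partial_r\rangle$.

The slices of $E$ and $E^*$ have the same area. By the divergence theorem, $\int_{\partial^*E}\zeta(r)\nu_rf=\int_\Pi\zeta(r)\nu_rf$ for every Lipschitz $\zeta$ with compact support in $\{\sn r>0\}$. By dominated convergence the same holds for $\zeta=\varphi$. The coarea formula and the isoperimetric inequality in $S_r$ give
\[
\int_{\partial^*E}\chi\sqrt{1-\nu_r^2}\,f=\int\chi f\,\Haus^{n-2}(\partial^*E\cap S_r)\,dr\ge\int_\Pi\chi\sqrt{1-\nu_r^2}\,f.
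\]
Since $\nu_r=\varphi$ on $\Pi$, we obtain
\[
P_f(E)\ge\int_{\partial^*E}\Bigl(\varphi\nu_r+\chi\sqrt{1-\nu_r^2}\Bigr)f\ge P_f(E^*).
\]
Equality must hold. Therefore almost every slice of $E$ is a cap, and $\partial_\nu\rho=h_0$ on the regular part of $\partial E$.

Differentiating the last relation, we see that the tangential gradient of $\rho$ lies in the kernel of $A$. For almost every $r$, the regular part is tangent along its intersection with $S_r$ to a rotated copy of $\Pi$. So $A$ also vanishes on the tangent spaces of that intersection. Hence $A\equiv0$. The singular set is too small to disconnect a hyperplane, so $\partial E$ contains a rotated copy of $\Pi$. Since $P_f(E)=P_f(E^*)$, it contains nothing else.
\end{proof}

\subsection{Reduction to a curve}
Let $E$ be isoperimetric. The singular set of $\partial E^*$ is invariant under rotations about the axis. Orbits off the axis have dimension $n-2$, so singular points can only lie on the axis. A tangent cone at such a point is a minimal cone of revolution, hence a hyperplane. Thus $\partial E^*$ is regular everywhere, and meets the axis perpendicularly.

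\begin{lemma}\label{lem:curve}
Every component of $\partial E^*$ is generated by a curve $\gamma:[0,\ell)\to M_+^2$, parametrized by arc length, such that $\gamma(0)$ is on the axis, $y>0$ on $(0,\ell)$, and
\begin{equation}\label{eq:mono}
\dot\rho\ge0.
\end{equation}
Either $\ell<\infty$ and $\gamma$ ends on the axis, or $\ell=\infty$ and $\rho\to\infty$.
\end{lemma}
\begin{proof}
The indicator function of $E^*$ is non-increasing in $\alpha$. So the outer normal satisfies $\langle\nu,\partial_\alpha\rangle\ge0$, and $\dot\rho$ has one sign along each generating curve. In particular, no generating curve closes up inside $\{y>0\}$. Orient the curve so that \eqref{eq:mono} holds. Followed backwards it stays bounded, and since it is properly embedded it reaches the axis. Followed forwards it reaches the axis or leaves every compact set.
\end{proof}

Let $\nu$ now be either of the two unit normal fields along $\gamma$. Define the curvature $\kappa$ by $\nabla_{\dot\gamma}\nu=\kappa\dot\gamma$, and put
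\[
h=\partial_\nu\rho,\qquad u=\partial_\nu y,\qquad k=u/y.
\]
The function $k$ is the curvature of the comparison circle $C_t$ of \cite{Chambers,Silini}. It is the principal curvature in the directions of rotation, so
\begin{equation}\label{eq:ode}
H=\kappa+(n-2)k,\qquad H-\Phi'(\rho)h=\lambda.
\end{equation}
At an endpoint on the axis, $k$ extends continuously and $k=\kappa$. Reversing $\nu$ changes the sign of $\kappa,k,h,u$ and $\lambda$.

The Hessians of $\rho$ and $y$ are multiples of $g$, and therefore
\begin{equation}\label{eq:frenet}
\dot h=\kappa\dot\rho,\qquad\dot u=\kappa\dot y,\qquad\dot k=(\kappa-k)\,\dot y/y.
\end{equation}
Finally, the last identity in \eqref{eq:y} reads $\dot y\dot\rho+uh=y\cs r$. Hence
\begin{equation}\label{eq:zero}
\dot y\,\dot\rho=y\cs r\qquad\text{at every zero of $k$ in }(0,\ell).
\end{equation}

\section{The proof}\label{sec:proof}
Theorems \ref{thm:H}, \ref{thm:S} and \ref{thm:half} rest on two lemmas, which we prove in Section \ref{sec:lemmas}. Let $E$ be isoperimetric, and let $\Pi_0$ be the hyperplane through $o$ orthogonal to the axis.

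\begin{lemma}[The flatness lemma]\label{lem:flat}
If $f$ is Gaussian, then every component of $\partial E^*$ is a hyperplane or a centered sphere.
\end{lemma}

\begin{lemma}[The half-space lemma]\label{lem:side}
If $K\le0$ and $f$ is super-Gaussian, then every component of $\partial E^*$ is equal to $\Pi_0$ or disjoint from it.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:H}]
By Lemmas \ref{lem:flat} and \ref{lem:spheres}, all components of $\partial E^*$ are hyperplanes. Each of them crosses every large sphere $S_r$. The slices of $E^*$ are caps, so there is only one component. By Lemma \ref{lem:rigid}, $E$ is a half-space. The volume of a half-space is a strictly monotone function of the signed distance of its boundary from $o$. Hence all half-spaces of volume $v$ are rotations of $E$, and all are isoperimetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
By Lemmas \ref{lem:flat} and \ref{lem:spheres}, the components of $\partial E^*$ are great spheres, or spheres $S_R$ with $R\ge\pi/2$. We claim that there is only one.

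A great sphere through $o$ meets every other such hypersurface, so we may assume that no component contains $o$. Then the components are disjoint, and each separates $o$ from $-o$. Take the normal pointing to the side of $-o$. A great sphere at distance $a>0$ from $o$ has $H_f=-\beta\sin a<0$, and $S_R$ has $H_f=(n-1)\cot R-\beta\sin R<0$. On one of any two consecutive components this normal points out of $E^*$, and on the other it points in. This contradicts the constancy of \eqref{eq:cmc}, and proves the claim.

By Lemma \ref{lem:rigid}, $E$ is therefore a hemisphere, a ball about $-o$ of radius less than $\pi/2$, or the complement of such a ball. A reflection shows that the volume of a hemisphere decreases strictly as its center moves away from $o$. So the three families have volumes in $[v_0,1-v_0]$, $(0,v_0)$ and $(1-v_0,1)$ respectively. Each volume occurs once, up to rotations about $o$.
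\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
Let $V_f(E)=1/2$. If $\partial E^*$ is disjoint from the connected set $\Pi_0$, then the slices of $E^*$ are either all larger or all smaller than hemispheres. This is impossible. By Lemma \ref{lem:side}, $\Pi_0$ is thus a component of $\partial E^*$. Since the slices are caps, $E^*$ is a half-space bounded by $\Pi_0$. We conclude by Lemma \ref{lem:rigid}.
\end{proof}

\begin{remark}
Theorem \ref{thm:H} gives the isoperimetric profile in terms of the Bessel functions $K_\mu$. Indeed, $\int_{H^m_{\R}}e^{-b\cosh r}=2(2\pi/b)^{(m-1)/2}K_{(m-1)/2}(b)$. So a half-space whose boundary is at distance $a$ from $o$ has perimeter
\[
\sqrt{\frac\beta{2\pi}}\;\frac{K_{(n-2)/2}(\beta\cosh a)}{(\cosh a)^{(n-2)/2}\,K_{(n-1)/2}(\beta)}.
\]
\end{remark}

\subsection{Proof of the two lemmas}\label{sec:lemmas}
Fix a curve $\gamma$ as in Lemma \ref{lem:curve}. We measure how far it is from its comparison circle by
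\[
W:=y^{n-1}e^{-\Phi(\rho)}(\kappa-k).
\]

\begin{lemma}\label{lem:key}
On $(0,\ell)$ we have
\begin{equation}\label{eq:key}
\dot W=y^{n-1}e^{-\Phi}\,\dot\rho\,\bigl(\Phi'k+\Phi''h\bigr).
\end{equation}
Moreover, $W(0)=0$ and $\liminf_{s\to\ell}|W(s)|=0$.
\end{lemma}
\begin{proof}
Put $D=\kappa-k$, so that $H=D+(n-1)k$. Differentiating \eqref{eq:ode} and using \eqref{eq:frenet}, we get
\[
\dot D+(n-1)\frac{\dot y}{y}D=\dot H=\dot\rho\,\bigl(\Phi'\kappa+\Phi''h\bigr)=\Phi'\dot\rho\,D+\dot\rho\,\bigl(\Phi'k+\Phi''h\bigr).
\]
This is \eqref{eq:key}. At an endpoint on the axis, $W$ tends to zero.

Suppose that $\ell=\infty$, so that $K\le0$. Each of $y$, $|u|$ and $|h|$ is at most $1+\rho$, and $|H|\le|\lambda|+\Phi'|h|$. Since $y^{n-1}D=y^{n-1}H-(n-1)y^{n-2}u$, it follows that
\[
|W|\le C(1+\rho)^n\bigl(1+\Phi'(\rho)\bigr)e^{-\Phi(\rho)}.
\]
The function $\Phi$ is increasing and grows at least linearly, so the right-hand side is integrable in $\rho$. Since $\rho$ takes every large value along $\gamma$, the lower limit is zero.
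\end{proof}

We first deal with curves that leave the axis with zero curvature.

\begin{lemma}\label{lem:start}
Suppose that $k(0)=0$, and that $f$ is Gaussian or $\gamma(0)=o$. Then $\gamma$ generates a hyperplane.
\end{lemma}
\begin{proof}
Let $N(s)=\sup_{[0,s]}(|k|+|\kappa|)$, and take $s$ so small that $\dot y\ge1/2$ on $[0,s]$. If $f$ is Gaussian, the term $\Phi''h$ in \eqref{eq:key} vanishes. If $\gamma(0)=o$, then \eqref{eq:frenet} gives $|h|\le\rho N$, and hence
\[
\int_0^s\dot\rho\,\Phi''|h|\le\rho(s)\,\Phi'(\rho(s))\,N(s)\le CsN(s).
\]
In both cases, integrating \eqref{eq:key} gives $|\kappa-k|\le CsN(s)$. By \eqref{eq:frenet} we then have $|\dot k|\le CN(s)$. So $N(s)\le CsN(s)$, and $N$ vanishes for small $s$.

Thus $\gamma$ begins as a geodesic perpendicular to the axis. Under either hypothesis this whole geodesic solves \eqref{eq:ode}. We conclude by uniqueness for that equation in $\{y>0\}$.
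\end{proof}

Once $k$ is positive, the curve bends at least as fast as its comparison circle, until it points straight at the axis.

\begin{proposition}[Upper curve]\label{prop:upper}
Suppose that $\gamma$ does not generate a centered sphere. Let $(s_0,s_1)\subset(0,\ell)$ be a maximal interval on which $k>0$. Assume that $W(s_0)\ge0$, and that either $f$ is Gaussian or $h>0$ immediately after $s_0$. Then
\[
s_1<\ell,\qquad\kappa>0\ \text{ on }(s_0,s_1],\qquad\dot y(s_1)<0.
\]
Consequently, $K=1$ and $r(s_1)\ge\pi/2$.
\end{proposition}
\begin{proof}
As long as $\Phi''h\ge0$, the function $W$ is non-decreasing by \eqref{eq:key} and \eqref{eq:mono}. Then $\kappa\ge k>0$, and $h$ is non-decreasing by \eqref{eq:frenet}. So the condition $\Phi''h\ge0$ persists on all of $(s_0,s_1)$.

Suppose that $W\equiv0$ on this interval. Then $\dot\rho\equiv0$ by \eqref{eq:key}, and $k$ is a positive constant by \eqref{eq:frenet}. By maximality the interval is $(0,\ell)$, and $\gamma$ generates a centered sphere. This is excluded, so $W$ has a positive lower bound near $s_1$.

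Lemma \ref{lem:key} now gives $s_1<\ell$. Hence $u(s_1)=0$ and $\kappa(s_1)>0$. Since $u>0$ before $s_1$ and $\dot u=\kappa\dot y$, we have $\dot y(s_1)\le0$. If equality held, then $\nabla y=0$ at $\gamma(s_1)$. By \eqref{eq:y} we would have $K=1$, $y(s_1)=1$ and $\ddot y(s_1)=-1$. Then $\dot u>0$ just before $s_1$, which is absurd.

Finally, \eqref{eq:zero} and \eqref{eq:mono} give $\cs r(s_1)\le0$.
\end{proof}

For $K\le0$ this is already a contradiction. On the sphere we follow the curve further, and use mean convexity as in the last step of \cite{Chambers,Silini}.

\begin{proposition}[The curl]\label{prop:curl}
If $f$ is Gaussian and $k(0)>0$, then $\gamma$ generates a centered sphere.
\end{proposition}
\begin{proof}
Suppose not, and apply Proposition \ref{prop:upper} with $s_0=0$. We obtain $K=1$, $r(s_1)\ge\pi/2$ and $\dot u(s_1)<0$. Let $(s_1,s_2)$ be the maximal interval on which $k<0$.

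By \eqref{eq:ode} and \eqref{eq:frenet}, $\dot H=\beta\kappa\dot\rho$. Hence $H(s_1)\ge H(0)=(n-1)k(0)>0$. On $(s_1,s_2)$ we have $\kappa=H-(n-2)k\ge H$, so $H$ is non-decreasing there as long as it is positive. Thus $\kappa\ge H(0)>0$ on $[s_1,s_2]$.

The function $u=yk$ is negative on $(s_1,s_2)$ and vanishes at $s_2$. This includes the case $s_2=\ell$, because $\gamma$ ends on the axis. Since $\dot u=\kappa\dot y$, it follows that $\dot y(s_2)\ge0$. As $\dot y(\ell)=-1$, we must have $s_2<\ell$.

Now \eqref{eq:zero} gives $r(s_2)\le\pi/2$. By \eqref{eq:mono}, $r\equiv\pi/2$ on $[s_1,s_2]$. So this arc is a geodesic, which contradicts $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
Choose $\nu$ so that $k(0)\ge0$, and apply Lemma \ref{lem:start} or Proposition \ref{prop:curl}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:side}]
By Lemma \ref{lem:spheres}, $\gamma$ does not generate a centered sphere.

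Suppose first that $\gamma(0)=o$, and choose $\nu$ so that $k(0)\ge0$. If $k(0)>0$, then $\dot h=\kappa\dot\rho>0$ for small $s>0$. So $h>0$ immediately after $0$, and Proposition \ref{prop:upper} contradicts $K\le0$. Hence $k(0)=0$, and $\gamma$ generates $\Pi_0$ by Lemma \ref{lem:start}.

Otherwise, after a reflection, $\xi(0)>0$. Choose $\nu(0)=Y$. Then the frame $(\nu,\dot\gamma)$ is oriented like $(Y,X)$, and \eqref{eq:fermi} gives
\[
\dot\xi=-u/\cs^2\eta.
\]
Suppose that $\xi$ vanishes for the first time at some $\bar s\le\ell$. Then $k>0$ somewhere in $(0,\bar s)$. Let $(s_0,s_1)$ be the maximal interval around such a point on which $k>0$. Note that $\xi(s_0)>0$.

If $s_0=0$, then $W(s_0)=0$ and $\nu(s_0)=Y$. If $s_0>0$, then $u(s_0)=0$, and \eqref{eq:zero} gives $\dot y(s_0)>0$. So $\dot\gamma(s_0)=X$ and again $\nu(s_0)=Y$. Moreover $\kappa\dot y=\dot u\ge0$ at $s_0$, whence $W(s_0)\ge0$.

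In both cases $h(s_0)=\sn\xi(s_0)>0$ by \eqref{eq:fermi}, and Proposition \ref{prop:upper} contradicts $K\le0$. Therefore $\xi>0$ along the whole component.
\end{proof}

\section{Exponential power densities}\label{sec:power}
For $p\ge2$ the density $e^{-|x|^p}$ is super-Gaussian, so Theorem \ref{thm:power} follows from Theorem \ref{thm:half}. For $p<2$ the term $\Phi''h$ in \eqref{eq:key} has the wrong sign. We then estimate the perimeter of the symmetrized set directly.

Let $I$ be the isoperimetric profile of the standard Gaussian measure on $\R$. Put $d=n-1\ge2$, and let $J$ be the profile of the uniform probability measure on $S^d$. We use three known inequalities.
\begin{enumerate}
\item[(a)] We have $J\ge cI$, with equality at $1/2$, where $c=\sqrt2\,\Gamma(\frac{d+1}2)/\Gamma(\frac d2)\le\sqrt d$. See \cite{BM}.
\item[(b)] Let $e^{-U}dt$ be a probability measure on an interval, with $U''\ge L>0$. Then $I(\int\psi\,e^{-U})\le\int\sqrt{I(\psi)^2+\psi'^2/L}\;e^{-U}$ for every locally absolutely continuous $\psi$ with values in $[0,1]$. This is Bobkov's inequality \cite{Bob97}, transported by the contraction of \cite{Caff}.
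\item[(c)] Let $\sigma$ be a log-concave probability measure on $\R$ with variance $\tau^2$. Then $\int|\psi|\,d\sigma\le C\tau\int|\psi'|\,d\sigma$ for every locally absolutely continuous $\psi$ with median zero, where $C$ is universal. See \cite{Bob99}.
\end{enumerate}

Fix $p=1+\delta$ with $0<\delta<1$. After a dilation we may take $f\propto e^{-d|x|^p/p}$. Put $r=e^t$, and let $\sigma$ be the probability measure proportional to $e^{-U}dt$, where
\[
U(t)=d\,(e^{pt}/p-t).
\]
Given a set $E$, let $\psi(t)\in[0,1]$ be the fraction of $S_r$ that it occupies, and put $w=\psi-\frac12$. Let $P_0$ be the weighted area of $\Pi_0$.

\begin{proposition}\label{prop:bobkov}
There are $c_0,C>0$ and $n(p)$, depending only on $p$, such that for $n\ge n(p)$ every set $E$ satisfies
\begin{equation}\label{eq:quant}
\frac{P_f(E)}{P_0}\ge1+c_0\int w^2\,d\sigma-C\Bigl(V_f(E)-\frac12\Bigr)^2.
\end{equation}
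\end{proposition}
\begin{proof}
By truncation and polyhedral approximation \cite[Chapter 13]{Maggi}, we may assume that $E$ is a bounded polyhedron. Then $\psi$ is locally absolutely continuous. The coarea formula and the triangle inequality on each slice give $P_f(E)/P_0\ge J(\frac12)^{-1}\int\sqrt{J(\psi)^2+\psi'^2}\,d\sigma$. Setting $z=|\psi'|/c$, we deduce from (a) that
\begin{equation}\label{eq:slice}
I(\tfrac12)\,\frac{P_f(E)}{P_0}\ge\int\sqrt{I(\psi)^2+z^2}\,d\sigma.
\end{equation}
Put
\[
\Theta(z)=\frac{z^2}{\sqrt{1+z^2}},\qquad\mathcal S=\int\Theta(z)\,d\sigma,\qquad\varepsilon=\bigl|V_f(E)-\tfrac12\bigr|.
\]
For $|q|\le1$ and $b>0$ we have
\begin{equation}\label{eq:young}
|q|z\le bq^2+C_b\Theta(z).
\end{equation}

Under $\sigma$, the variable $de^{pt}/p$ has the gamma law of parameter $d/p$. Hence $t$ concentrates at $0$ as $n\to\infty$, and
\[
\Var(t)\le C/n,\qquad\Var(e^t)\le\frac Cn\Bigl(\int e^t\,d\sigma\Bigr)^2.
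\]

We first bound $w$ in terms of $\mathcal S$. Let $m$ be a median of $\psi$. Applying (c) to $(\psi-m)|\psi-m|$ gives $\int(\psi-m)^2d\sigma\le C\int|\psi-m|z\,d\sigma$. By \eqref{eq:young}, $\Var(\psi)\le C\mathcal S$. Next,
\[
V_f(E)-\tfrac12=\int we^t\,d\sigma\Big/\int e^t\,d\sigma.
\]
So, by the Cauchy--Schwarz inequality, the mean $\bar w=\int w\,d\sigma$ satisfies
\begin{equation}\label{eq:mean}
\bar w^2\le2\varepsilon^2+C\mathcal S/n,\qquad\text{and hence}\qquad\int w^2\,d\sigma\le C(\mathcal S+\varepsilon^2).
\end{equation}

Now put $t_0=-\delta/8$. Let $\zeta$ be equal to $1$ for $t\le t_0$, equal to $0$ for $t\ge t_0/2$, and affine in between. On its support $-U'\ge n/C$. An integration by parts gives
\[
\frac nC\int\zeta w^2\,d\sigma\le-\int\zeta w^2U'\,d\sigma=-\int(\zeta w^2)'\,d\sigma\le C\int\bigl(w^2+\sqrt n\,|w|z\bigr)\,d\sigma.
\]
Together with \eqref{eq:young} and \eqref{eq:mean}, this yields
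\begin{equation}\label{eq:tail}
\int_{t<t_0}w^2\,d\sigma\le Cn^{-1/2}(\mathcal S+\varepsilon^2).
\end{equation}

For $t\ge t_0$ we have
\[
U''=pde^{pt}\ge(1+\delta)(1-\delta/4)\,d\ge c^2/\theta,\qquad\text{where }\theta=(1+\delta/2)^{-1}.
\]
Let $\pi_0=\sigma(\{t\ge t_0\})$, which is at least $1/2$ for large $n$. Let $\bar w_0$ be the mean of $w$ conditioned on $\{t\ge t_0\}$. Since $\pi_0\bar w_0=\bar w-\int_{t<t_0}w\,d\sigma$, we have
\[
\pi_0\bar w_0^2\le4\bar w^2+4\int_{t<t_0}w^2\,d\sigma.
\]
We apply (b) to the conditioned measure, and use the bound $I(\frac12+q)\ge I(\frac12)-Cq^2$ for $|q|\le\frac12$. By \eqref{eq:mean} and \eqref{eq:tail},
\begin{align*}
\int\sqrt{I(\psi)^2+\theta z^2}\,d\sigma&\ge\pi_0\,I(\tfrac12+\bar w_0)+\int_{t<t_0}I(\psi)\,d\sigma\\
&\ge I(\tfrac12)-Cn^{-1/2}\mathcal S-C\varepsilon^2.
\end{align*}
Finally, since $I\le1$ and $1-\theta\ge\delta/3$,
\[
\sqrt{I(\psi)^2+z^2}-\sqrt{I(\psi)^2+\theta z^2}\ge\frac\delta6\,\Theta(z).
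\]
The right-hand side of \eqref{eq:slice} is therefore at least $I(\frac12)+(\delta/6-Cn^{-1/2})\mathcal S-C\varepsilon^2$. For large $n$, this and \eqref{eq:mean} give \eqref{eq:quant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
It remains to treat $1<p<2$. If $V_f(E)=1/2$, then $P_f(E)\ge P_0$ by \eqref{eq:quant}. Equality forces $\psi=1/2$ almost everywhere, so that $E^*$ is a half-space. The density is $C^1$, and Lemma \ref{lem:rigid} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For a log-concave probability measure on $\R^n$, the quotient of \eqref{eq:problem} by $v$ is non-increasing in $v$, see \cite{Milman}. So the infimum is $2P_0$. The formula follows from $\int_{\R^m}e^{-|x|^p}dx=\omega_m\Gamma(1+m/p)$.
\end{proof}

\begin{remark}\label{rmk:one}
Let $f\propto e^{-|x|}$. The centered ball of volume $1/2$ has radius $R=n-\frac13+O(1/n)$, see \cite{Choi}. By Stirling's formula, its perimeter and that of a central half-space are
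\begin{align*}
\frac{R^{n-1}e^{-R}}{\Gamma(n)}&=\frac1{\sqrt{2\pi n}}\Bigl(1+\frac7{36n}+O(n^{-2})\Bigr),\\
\frac{\omega_{n-1}}{n\,\omega_n}&=\frac1{\sqrt{2\pi n}}\Bigl(1+\frac1{4n}+O(n^{-2})\Bigr).
\end{align*}
The ball has smaller perimeter for all large $n$. Hence the range $p>1$ in Theorem \ref{thm:power} cannot be extended to $p=1$.
\end{remark}

\end{document}
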